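\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\mdr}{M_{dR}}
\newcommand{\mb}{M_B}
\newcommand{\mhod}{M_{Hod}}
\newcommand{\rh}{\mathrm{RH}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
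\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\adj}{adj}

\title{Counting algebraic points in the Riemann--Hilbert correspondence in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}\label{introduction}

Let $X$ be a connected smooth projective complex variety and fix a rank $r\geq1$. Write $\mdr$ for the moduli space of rank $r$ vector bundles with integrable connection on $X$, and $\mb$ for the character variety of rank $r$ representations of $\pi_1(X)$. Taking monodromy gives an isomorphism of analytic spaces
\[\rh:\mdr^\an\xrightarrow{\ \sim\ }\mb^\an\]
(see \cite{Sim94}). The variety $\mb$ is defined over $\Q$, and $\mdr$ is defined over $\Qb$ whenever $X$ is. One analytic space thus carries two notions of algebraic subvariety and two notions of algebraic point. The basic transcendence question is how rarely they agree.

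In rank one, Simpson \cite{Sim93} answered both parts of the question. An irreducible subvariety that is algebraic on both sides, or \emph{bi-algebraic}, is a translate of a subtorus. A point that is defined over $\Qb$ on both sides is torsion. Oswal \cite{Osw24} reproved the first statement using o-minimality, and Pila--Tsimerman \cite{PT26} derived it from an Ax--Schanuel theorem. All of these arguments use the group law of the rank one moduli spaces. In higher rank, Simpson's ``standard conjecture'' \cite{Sim90} predicts that a point defined over $\Qb$ on both sides is of geometric origin. This is open.

In other transcendence problems the main tool for showing that such points are rare is the counting theorem of Pila--Wilkie \cite{PW06}. It does not apply to $\rh$, which already in rank one is not definable in any o-minimal structure \cite[\S1]{Osw24}. We show that its conclusion holds nevertheless. It holds in every rank, on the whole moduli space, and in the strong form that Wilkie conjectured for $\R_{\exp}$: the bound is polynomial in the degree and the \emph{logarithmic} height.

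Fix a closed embedding $\mb\subseteq\A^n$ over $\Q$ and a locally closed embedding $\mdr\subseteq\PP^m$. Let $\dist$ be the chordal distance on $\PP^m(\C)$. The \emph{size} of an algebraic point $z$ of an affine or projective space is the larger of its degree $[\Q(z):\Q]$ and its absolute logarithmic Weil height.

\begin{theorem}\label{graph-theorem}
There is a constant $\kappa$ such that the following hold for all $t\geq2$.
\begin{enumerate}[label=(\alph*)]
\item If $X$ and the embedding of $\mdr$ are defined over $\Qb$, there are at most $t^\kappa$ points $x\in\mdr$ such that $x$ and $\rh(x)$ are both algebraic of size at most $t$.
\item More generally, for any $X$, there are at most $t^\kappa$ pairs of points $z\in\PP^m(\Qb)$, $y\in\mb(\Qb)$ of size at most $t$ such that
\[\dist\bigl(z,\rh^{-1}(y)\bigr)\leq\exp(-t^\kappa).\]
\end{enumerate}
\end{theorem}

A positive-dimensional variety over $\Qb$ has at least $e^{ct}$ points of size at most $t$, for some $c>0$ and all large $t$. Applying (a) with $e^{\epsilon t}$ in place of $t$, for small $\epsilon$, gives the following. On any positive-dimensional $\Qb$-subvariety of $\mdr$, all but an exponentially small proportion of the points of size at most $t$ have monodromy that is either transcendental or of size greater than $e^{\epsilon t}$. Part (b) is a transcendence measure for $\rh$ with polynomially many exceptions. Some exceptions must be allowed, because of the local systems of geometric origin.

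The next two theorems make no arithmetic assumption on the de Rham side. In both, $X$ and $Z$ may be defined over $\C$.

\begin{theorem}\label{affine-theorem}
Let $Z\subseteq\mdr$ be a closed subvariety which is affine. There is a constant $\kappa$ such that for all $t\geq2$, the set $\rh(Z)$ contains at most $t^\kappa$ algebraic points of size at most $t$.
\end{theorem}

This applies to every closed curve in $\mdr$, since the Stein space $\mdr^\an$ contains no complete curve. When $X$ is a curve of genus at least two, it also applies to the affine space of $\SL_r$-opers, whose monodromy map is proper (\cite{GKM00} for $r=2$, and \cite[\S4]{Wen16}). For example, at most $(\log T)^\kappa$ characters of representations into $\SL_2(\Z[i])$, with coordinates bounded by a large number $T$, are holonomies of projective structures on a given compact Riemann surface.

For a general subvariety we obtain a Diophantine criterion for bi-algebraicity.

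\begin{theorem}\label{criterion-theorem}
Let $Z\subseteq\mdr$ be an irreducible closed subvariety, and let $W$ be the smallest closed $\Qb$-subvariety of $\mb$ containing $\rh(Z)$. Exactly one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $\rh(Z)=W$. In particular, $Z$ is bi-algebraic.
\item There is a constant $\kappa$ such that for all $t\geq2$, the algebraic points of $\rh(Z)$ of size at most $t$ lie in an algebraic set of dimension less than $\dim W$ and degree at most $t^\kappa$.
\end{enumerate}
\end{theorem}

\subsection*{Strategy of the proof}

In rank one, $\rh^{-1}$ is given by theta functions and their derivatives. On the part of the torus $\mb$ where the coordinates are at most $e^R$, these are bounded by $\exp(O(R^2))$. In \S\ref{growth-section} we show that this much survives in every rank, although the group law does not. Automorphic forms of weight about $R$, twisted by a representation of norm at most $e^R$, can be deformed along with the representation by an explicit integral. From them we build homogeneous coordinates for $\rh^{-1}$ that are bounded by $\exp(O(R^2))$ and are not small at a prescribed point. The lower bound uses Simpson's compactification of $\mdr$.

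In \S\ref{counting-section} we prove a counting theorem for any map with such coordinates. Their Taylor polynomials converge so quickly that the points to be counted lie extremely close to a complex hypersurface. The box principle then places them exactly on a hypersurface over $\Q$. To iterate, we must repeat this inside subvarieties whose degrees and heights grow with $t$. We show that it is enough to know that no algebraic \emph{curve} stays too close to the set being counted.

We check this condition in \S\ref{proof-section}. As the monodromy grows, a point of $\mdr$ approaches the boundary at a rate that is a power of the \emph{logarithm} of the traces. An algebraic curve cannot approach anything at such a rate.

\subsection*{Related work and what remains open}

Counting points by auxiliary hypersurfaces goes back to Bombieri--Pila \cite{BP89}, and the induction on dimension to \cite{PW06}. For the use of the box principle in this context see \cite{Wil15}. Polylogarithmic bounds in higher dimension are known for sets defined by restricted elementary or Pfaffian functions \cite{BN17,BNZ24}, in certain sharply o-minimal structures \cite{BCN26}, and for leaves of foliations over number fields \cite{Bin22}. Our condition on curves plays the role that the distance to unlikely intersections plays in \cite{Bin22}. For functions of one variable there are such bounds under hypotheses of a different kind, for instance on growth \cite{Mas11,CP07,BJ15,CY18}. The idea of using growth at infinity in place of a differential equation comes from that work.

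We do not prove the standard conjecture, and our theorems do not show that any particular connection has transcendental monodromy. Nor do we prove a counting theorem for an arbitrary $Z$ outside its bi-algebraic subvarieties. By our method this would require a quantitative Ax--Lindemann theorem in higher rank, describing the curves of $\mb$ that lie in or near $\rh(Z)$. We have not tried to compute $\kappa$.

\section{The growth of the inverse Riemann--Hilbert map}\label{growth-section}

Unless otherwise stated, $\|\cdot\|$ is the largest absolute value of a coordinate or coefficient. The constants $c$, $C$ and those in $O(\cdot)$ depend only on the fixed data and may change from line to line. We use \L ojasiewicz's inequality in the following form.

\begin{itemize}
\item[(\L)] If $f$ and $g\geq2$ are semialgebraic functions and $f$ is bounded above on each set $\{g\leq T\}$, then $f\leq g^c$ for some $c$.
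\end{itemize}

Let $\partial\mdr$ be the complement of $\mdr$ in its closure in $\PP^m$. A point $x\in\mdr$ has a Betti and a de Rham measure of largeness,
\[\rho(x)=2+\log^+\|\rh(x)\|,\qquad \delta(x)=2+\dist(x,\partial\mdr)^{-1}.\]
The last term is zero if the boundary is empty. Both functions are continuous and proper, and $\delta$ is semialgebraic.

\begin{definition}
Let $U\subseteq\A^N$ be a closed subvariety. A holomorphic map $\Psi:U(\C)\to\PP^m(\C)$ is \emph{quasi-polynomial} if there is a constant $c$ with the following property. For every $R\geq2$ and every $u_0\in U(\C)$ with $\|u_0\|\leq e^R$, there is a holomorphic map $\theta$ from the polydisc $\{u\in\C^N:\|u\|\leq e^R\}$ to $\C^{m+1}$ such that
\[\sup\|\theta\|\leq\exp(R^c),\qquad \|\theta(u_0)\|\geq1,\]
and $\theta(u)$ lies on the line $\Psi(u)$ for every point $u$ of $U$ in the polydisc. The value $\theta(u)=0$ is allowed.
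\end{definition}

The following proposition is all that we shall use about $\rh$.

\begin{proposition}\label{growth-prop}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item There is a constant $c$ such that $\delta\leq\rho^c$ and $\rho\leq\delta^c$ on $\mdr$.
\item There are finitely many closed $\Q$-subvarieties $U\subseteq\A^N$ with the following properties. The first $n$ coordinates define quasi-finite morphisms $y:U\to\mb$ whose images cover $\mb$, and each map $\Psi=\rh^{-1}\circ y:U(\C)\to\PP^m(\C)$ is quasi-polynomial.
\end{enumerate}
\end{proposition}

We first pass to a curve. Choose a smooth projective curve $\Sigma$ of genus at least two and a morphism $\Sigma\to X$ that is surjective on fundamental groups. A general complete intersection curve of high degree in $X\times\PP^2$ will do. Pullback embeds $\mb$ as a closed subvariety of $\mb(\Sigma)$. It is algebraic on the de Rham side and commutes with $\rh$, so it also embeds $\mdr$ as a closed subvariety of $\mdr(\Sigma)$.

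Write $\Sigma=\Gamma\backslash\Delta$, where $\Delta$ is the unit disc, and fix a compact fundamental polygon $\cF$ containing $0$. Fix a finite symmetric generating set $S$ of $\Gamma$. We regard $\Rep=\Hom(\pi_1(X),\gl_r)$ as a closed subvariety of $\Mat_r^S$. For $w\in\Rep(\C)$, let $E_w$ be the flat bundle on $\Sigma$ whose sections are the $\C^r$-valued functions on $\Delta$ with $s(\gamma z)=w(\gamma)s(z)$. Fix a nonzero holomorphic one-form $\eta$ on $\Sigma$, with divisor $K$, and write its lift to $\Delta$ as $\omega(z)\,dz$.

We next recall Simpson's construction of the moduli of $\lambda$-connections (\cite[I, \S\S3--4]{Sim94}, \cite[\S4]{Sim97}). A $\lambda$-connection satisfies $\nabla(fs)=f\nabla s+\lambda\, s\otimes df$. It is a Higgs field if $\lambda=0$, and it is automatically semistable if $\lambda\neq0$. Semistable $\lambda$-connections $(E,\nabla)$ of rank $r$ and degree zero on $\Sigma$ form a bounded family. Fix a large $k_0$, so that $E(k_0K)$ is always globally generated with vanishing $H^1$. There is a fine moduli scheme $\cQ$ of tuples
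\[q=(\lambda,E,\nabla,s_1,\ldots,s_p),\]
where $s_1,\ldots,s_p$ is a basis of $H^0(E(k_0K))$. Its good quotient by $\gl_p$ is the Hodge moduli space $\mhod(\Sigma)$.

We need explicit coordinates on $\cQ$. Put $s_i'=\nabla s_i/\eta$, a section of $E((k_0+2)K)$. The $s_i$ and $s_i'$ present $E$ as a quotient of $\cO(-k_0K)^p\oplus\cO(-(k_0+2)K)^p$. This identifies $\cQ$ with a locally closed subscheme of $\A^1\times\mathrm{Quot}$: the existence of $\nabla$ with $\nabla s_i=\eta s'_i$ is a closed condition, and the other conditions are open. Grothendieck's projective embedding of $\mathrm{Quot}$ takes the following form. Fix a large $l$. Multiplying the $s_i$ and the $s_i'$ by fixed bases of $H^0(\cO((l-k_0)K))$ and $H^0(\cO((l-k_0-2)K))$ respectively gives a list of sections spanning $H^0(E(lK))$. This space has a fixed dimension $p'$. Fix enough points $x_j\in\Sigma\setminus K$ that a section of $E(lK)$ is always determined by its values at the $x_j$. Let $\mathbf M(q)$ be the matrix whose columns are the values of the listed sections, in any frames of the fibres $E_{x_j}$. It has rank $p'$. Its $p'\times p'$ minors in any fixed $p'$ rows either all vanish or form the Pl\"ucker vector of $q$.

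Let $\cQ'\subseteq\cQ$ be the reduced locus where $\lambda\neq0$ and the class of $(E,\lambda^{-1}\nabla)$ lies in $\mdr$. It is closed in $\{\lambda\neq0\}$. Taking this class gives a morphism $\mu:\cQ'\to\mdr\subseteq\PP^m$. Since $\cQ'$ is quasi-projective, there are finitely many $(m+1)$-tuples $\Phi_\beta$ of polynomials in $\lambda$ and the Pl\"ucker coordinates, each homogeneous of positive degree in the latter, with the following property. For every $q\in\cQ'$, all the vectors $\Phi_\beta(q)$ lie on the line $\mu(q)$, and at least one is nonzero.

We use two further results. First, the complement in $\mhod(\Sigma)$ of the nilpotent Higgs bundles has a proper geometric quotient by the scaling action of $\mathbb G_m$ \cite[\S11]{Sim97}. Second, every compact subset of a good quotient by a reductive group is the image of a compact set of points with closed orbits \cite{Nee85}. Applying the second result to both quotients gives a compact set $\cK\subseteq\cQ(\C)$ such that:
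\begin{itemize}
\item at the points of $\cK$ with $\lambda=0$, the Higgs field is not nilpotent;
\item every semisimple flat bundle of rank $r$ on $\Sigma$ is isomorphic to $(E,\lambda^{-1}\nabla)$ for some point of $\cK$ with $\lambda\neq0$.
\end{itemize}
After enlarging $\cK$ slightly, we may assume that it is semialgebraic. Let $\cK^\circ$ be the semialgebraic set of semisimple points of $\cK\cap\cQ'$. Then $\mu(\cK^\circ)=\mdr$.

Using finitely many local holomorphic frames and a partition of unity, we give the universal bundle over $\Sigma\times\cK$ a Hermitian metric. Its curvature along $\Sigma$ is uniformly bounded, and so are the matrices of $\nabla$ in these frames. By Gronwall's inequality,
\begin{equation}\label{gronwall}
\parbox{0.86\textwidth}{if $q\in\cK$ and $\lambda\neq0$, a flat frame of $\lambda^{-1}\nabla$ on $\Delta$ that is orthonormal at $0$, and its dual frame, have norm at most $e^{C/|\lambda|}$ on any fixed compact set.}
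\end{equation}

The proof of Proposition \ref{growth-prop} needs three lemmas. Estimates like the first were proved by Simpson \cite{Sim91} and, for projective structures, by Dumas \cite{Dum17}. We give a direct proof of the form we need.

\begin{lemma}\label{lambda-lemma}
For $q\in\cK^\circ$ we have $C^{-1}\rho(\mu(q))\leq|\lambda|^{-1}\leq C\rho(\mu(q))$.
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{gronwall}. For the second, put $R=\rho(\mu(q))$. By \cite{Nee85} and (\L), a semisimple representation with character $y$ has a conjugate of norm at most $(2+\|y\|)^c$. So $\lambda^{-1}\nabla$ has a flat frame $e_1,\ldots,e_r$ on $\Delta$ whose monodromy has norm at most $e^{CR}$. For $1\leq j\leq r$ set
\[f_j=\frac12\log\sum_{i_1<\cdots<i_j}|e_{i_1}\wedge\cdots\wedge e_{i_j}|^2 .\]
Then $|f_j(\gamma z)-f_j(z)|\leq CR$ for $\gamma\in S$. Hence the supremum of $f_j$ on a fixed compact disc is at most $\sup_\cF f_j+CR$. On such a disc $f_j+C|z|^2$ is subharmonic, by the curvature bound. The sub-mean value inequality now gives
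\begin{equation}\label{L1}
\Bigl\|f_j-\sup_\cF f_j\Bigr\|_{L^1}\leq CR\quad\text{on any fixed compact subset of }\Delta .
\end{equation}

Suppose the second inequality fails. Then there are $q_\nu\in\cK^\circ$ with $|\lambda_\nu|R_\nu\to0$, and we may assume that they converge to a Higgs bundle in $\cK$. Choose a small disc $\D\subseteq\Delta$ on whose closure the limiting Higgs field is nowhere nilpotent and the universal bundle has a holomorphic frame near the limit point. In this frame $\nabla_\nu=\lambda_\nu d+B_\nu\,dz$, with $B_\nu\to B$ uniformly. The flat frame is an invertible matrix $Y_\nu$ with $\lambda_\nu Y_\nu'=-B_\nu Y_\nu$.

Put $F=\wedge^jY_\nu$ and $f=\log|F|$, using the Hilbert--Schmidt norm. Then $f$ is subharmonic, $f=f_j+O(1)$, and
\[\frac{|F'|^2}{|F|^2}=|\operatorname{grad}f|^2+2\frac{\partial^2f}{\partial z\,\partial\bar z}.\]
By \eqref{L1} and the Riesz decomposition, both the Riesz mass of $f$ and the integral of $|\operatorname{grad}f|$ on the concentric disc of half the radius are $O(R_\nu)$. So the integral of $|F'|/|F|$ there is $O(R_\nu)$. Summing over $j$, we find $z_\nu\in\D$ at which
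\[|B_\nu\cdot\wedge^jY_\nu|\leq C|\lambda_\nu|R_\nu\,|\wedge^jY_\nu|\qquad(1\leq j\leq r),\]
where $B_\nu$ acts on exterior powers as a derivation.

Let $v_1,\ldots,v_r$ be orthonormal left singular vectors of $Y_\nu(z_\nu)$, in decreasing order of the singular values. The last inequality gives $B_\nu(z_\nu)\cdot(v_1\wedge\cdots\wedge v_j)\to0$. Passing to a subsequence, we obtain a point $z\in\overline\D$ and a basis with $B(z)\cdot(v_1\wedge\cdots\wedge v_j)=0$ for all $j$. Thus $B(z)$ preserves a full flag and has trace zero on each member of it. So $B(z)$ is nilpotent, a contradiction.
\end{proof}

\begin{lemma}\label{slice-lemma}
There are finitely many affine locally closed $\Q$-subvarieties $U\subseteq\Rep$, consisting of semisimple representations and quasi-finite over $\mb$, whose images cover $\mb$ and which have the following property. Fix a closed embedding $U\subseteq\A^N$, and write $w_u$ for the representation given by $u\in U$. If $w'$ is conjugate to $w_u$, then $w'=gw_ug^{-1}$ for some $g$ with
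\[\|g^{\pm1}\|\leq(2+\|u\|+\|w'\|)^c.\]
\end{lemma}

\begin{proof}
Up to conjugation, the image of a semisimple representation spans one of the finitely many block diagonal algebras $\cA=\bigoplus_i\Mat_{r_i}\otimes1_{m_i}\subseteq\Mat_r$. Let $\xi$ be a scheme-theoretic point of $\mb$. For some $\cA$, the variety of representations spanning $\cA$ has a nonempty fibre over $\xi$. Take a closed point of this fibre, and let $U$ be a small affine open subset of its closure. Then $U$ is quasi-finite over $\mb$ and dominates the closure of $\xi$. Moreover there are fixed elements $\gamma_i\in\Gamma$ such that the $w_u(\gamma_i)$ form a basis of $\cA$ for all $u\in U$. By Noetherian induction, finitely many such $U$ suffice to cover $\mb$.

Let $w'=g_0w_ug_0^{-1}$. The coordinates of an element of $\cA$ in the basis $w_u(\gamma_i)$ are regular functions of $u$. Hence for all unitary $a\in\cA$, the operator norm of $g_0ag_0^{-1}$ is at most $b=(2+\|u\|+\|w'\|)^c$. Averaging the inner product over the unitary group of $\cA$ gives a matrix $g_1$, with $\|g_1^{\pm1}\|\leq b$, such that all $g_1g_0ag_0^{-1}g_1^{-1}$ are unitary. Equivalent unitary representations are unitarily equivalent, so these matrices equal $g_2ag_2^{-1}$ for a single unitary $g_2$. Since $\cA$ is spanned by its unitary elements, we may take $g=g_1^{-1}g_2$.
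\end{proof}

For $w\in\Rep(\C)$, let $A_k(w)$ be the space of holomorphic maps $\sigma:\Delta\to\C^r$ with
\[\sigma(\gamma z)\gamma'(z)^k=w(\gamma)\sigma(z)\qquad(\gamma\in\Gamma).\]
Division by $\omega^k$ identifies $A_k(w)$ with $H^0(E_w(kK))$. The next lemma is a form of the classical construction of Poincar\'e series.

\begin{lemma}\label{deformation-lemma}
There is a constant $C_0\geq 1$ with the following property. Let $R\geq2$, $k\geq C_0R+2$, $w_0\in\Rep(\C)$ with $\|w_0\|\leq e^R$, and $\sigma\in A_k(w_0)$. Then there is a holomorphic map
\[\widehat\sigma:\{w\in\Mat_r^S(\C):\|w\|<2e^R\}\times\Delta\longrightarrow\C^r\]
such that $\widehat\sigma(w_0,\cdot)=\sigma$, and $\widehat\sigma(w,\cdot)\in A_k(w)$ whenever $w\in\Rep(\C)$. For $z$ in a fixed compact set, $\|\widehat\sigma(w,z)\|\leq e^{Ck}\sup_\cF\|\sigma\|$.
\end{lemma}

\begin{proof}
Choose a shortest word for each $\gamma\in\Gamma$. This defines $w(\gamma)$ as a polynomial in $w\in\Mat_r^S$. Define a function $\sigma_w$ almost everywhere on $\Delta$ by
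\[\sigma_w(\gamma\zeta)\gamma'(\zeta)^k=w(\gamma)\sigma(\zeta)\qquad(\zeta\in\cF,\ \gamma\in\Gamma).\]
Since $\Gamma$ is cocompact, the word length of $\gamma$ is $O(1-\log(1-|\zeta|^2))$ for $\zeta\in\gamma\cF$. Using $1-|\gamma\zeta|^2=|\gamma'(\zeta)|(1-|\zeta|^2)$, we get, for a suitable $C_0$,
\[\|\sigma_w(\zeta)\|\leq e^{C_0R}(1-|\zeta|^2)^{-k-C_0R}\sup_\cF\|\sigma\| .\]
Let $\widehat\sigma$ be the weighted Bergman projection
\[\widehat\sigma(w,z)=\frac{2k-1}{\pi}\int_\Delta\frac{(1-|\zeta|^2)^{2k-2}}{(1-z\bar\zeta)^{2k}}\,\sigma_w(\zeta)\,dA(\zeta).\]
The integrand is bounded, because $k\geq C_0R+2$. This gives holomorphy and the estimate. The projection fixes holomorphic functions that are integrable against the weight, and it commutes with the operators $f\mapsto (f\circ\gamma)\gamma'^k$. Now $\sigma_{w_0}=\sigma$, and $\sigma_w$ satisfies the transformation law of $A_k(w)$ when $w$ is a representation. The remaining assertions follow.
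\end{proof}

\begin{proof}[Proof of Proposition \ref{growth-prop}]
The sets $\cK\cap\cQ'\cap\{|\lambda|\geq\epsilon\}$ are compact. So (\L) gives, on $\cK^\circ$,
\begin{equation}\label{loj}
\delta(\mu(q))\leq(2+|\lambda|^{-1})^c,\qquad \max_\beta\|\Phi_\beta(q)\|\geq(2+|\lambda|^{-1})^{-c},
\end{equation}
where the Pl\"ucker vector is normalized to have norm one. Conversely, where $\delta\circ\mu$ is bounded so is $\rho\circ\mu$, and then so is $|\lambda|^{-1}$ by Lemma \ref{lambda-lemma}. Hence $|\lambda|^{-1}\leq\delta(\mu(q))^c$ by (\L). Together with Lemma \ref{lambda-lemma}, this proves (a).

For (b), take the varieties $U$ of Lemma \ref{slice-lemma}. Embed them so that the coordinates begin with those of $\mb$ and include the entries of $w_u$. Let $\|u_0\|\leq e^R$, put $w_0=w_{u_0}$, and choose $q=(\lambda,E,\nabla,s_1,\ldots,s_p)\in\cK^\circ$ with $\mu(q)=\Psi(u_0)$. Then $|\lambda|^{-1}\leq CR$. By \eqref{gronwall} and Lemma \ref{slice-lemma}, $\lambda^{-1}\nabla$ has a flat frame with monodromy exactly $w_0$ which, together with its dual, has norm at most $e^{CR}$ on fixed compact sets. We use it to identify $E$ with $E_{w_0}$.

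We wish to deform the sections $s_i$ along with $w$. Their weight $k_0$ is too small for Lemma \ref{deformation-lemma}, so we work in weight $k=k_0+\lceil C_0R\rceil+2$ and impose zeros. Choose a lift to $\cF$ of each zero of $\eta$. Let $L(\sigma)\in\C^J$ be the list of those Taylor coefficients of $\sigma$ at these lifts whose vanishing expresses divisibility by $\omega^{k-k_0}$. Here $J=O(k)$. For $w\in\Rep(\C)$, the kernel of $L$ on $A_k(w)$ is $\omega^{k-k_0}A_{k_0}(w)$.

We claim that there are $\tau_1,\ldots,\tau_J\in A_k(w_0)$, bounded by $e^{Ck}$ on $\cF$, which $L$ maps to the standard basis. Indeed, $H^1(E(k_0K))=0$ at every point of the compact set $\cK$, so $\bar\partial$ on $E(k_0K)$ can be solved with a uniform $L^2$ bound. Let $v$ be the vector monomial representing a basis vector, and let $\chi$ be a fixed cutoff function equal to $1$ near the corresponding zero. The $E(k_0K)$-valued form $\omega^{k_0-k}v\,\bar\partial\chi$ has norm at most $e^{Ck}$. So it equals $\bar\partial\alpha$ with $\|\alpha\|_{L^2}\leq e^{Ck}$, and $\alpha$ is holomorphic near the zeros of $\eta$. Then $\chi v-\omega^{k-k_0}\alpha$ is the required holomorphic section.

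Let $T(w)$ be the $J\times J$ matrix with columns $L(\widehat\tau_j(w,\cdot))$, so that $T(w_0)=1$. Put $\sigma_i=\omega^ks_i\in A_k(w_0)$, and define
\[s_i(w)=\omega^{-k}\Bigl(\det T(w)\,\widehat\sigma_i(w,\cdot)-\sum_{j=1}^J\bigl(\adj T(w)\,L(\widehat\sigma_i(w,\cdot))\bigr)_j\,\widehat\tau_j(w,\cdot)\Bigr).\]
The expression in brackets is killed by $L$. Hence $s_i(w)\in H^0(E_w(k_0K))$ for $w\in\Rep(\C)$. Also $s_i(w_0)=s_i$, since $L(\sigma_i)=0$. By Cauchy's estimates the entries of $T(w)$ and $L(\widehat\sigma_i)$ are at most $e^{Ck}$. So near fixed lifts of the points $x_j$, the functions $s_i(w)$ are holomorphic and bounded by $\exp(CR^2)$ for all $w$ in the polydisc.

Keep the value of $\lambda$ fixed and set $s_i'(w)=\lambda\,\omega^{-1}ds_i(w)/dz$. Form the matrix $\mathbf M(w)$ from the $s_i(w)$ and $s'_i(w)$ as before. In orthonormal frames, the largest $p'\times p'$ minor of $\mathbf M(q)$ is bounded below on $\cK$. The flat frame changes this by a factor at most $e^{CR}$. So we can choose $p'$ rows whose vector of minors $P(w)$ satisfies $\|P(w_0)\|\geq e^{-CR}$. In the same way, choose a $p\times p$ minor $b(w)$ of the matrix of values of the $s_i(w)$ with $|b(w_0)|\geq e^{-CR}$. By \eqref{loj}, for some $\beta$ the map
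\[\theta(w)=b(w)\,\Phi_\beta(\lambda,P(w))\]
satisfies $\|\theta(w_0)\|\geq e^{-CR}$. It is holomorphic and bounded by $\exp(CR^2)$ on the polydisc.

Suppose $w\in\Rep(\C)$ and $\theta(w)\neq0$. Then the $s_i(w)$ are linearly independent, so they are a basis of $H^0(E_w(k_0K))$. Together with $\lambda$ times the connection of $E_w$, they define a point of $\cQ'$ with Pl\"ucker vector $P(w)$. Therefore $\theta(w)$ represents the class of $E_w$ in $\mdr$. It remains to multiply $\theta$ by $e^{CR}$ and to regard it as a function of $u$.
\end{proof}

\section{A counting theorem for quasi-polynomial maps}\label{counting-section}

An integer polynomial has \emph{complexity} at most $t$ if its degree is at most $t$ and its coefficients are bounded by $e^t$. An algebraic subset of $\A^N$ has complexity at most $t$ if it is the zero set of at most $t$ such polynomials. By a \emph{curve of complexity at most $t$} we mean an irreducible component over $\C$ of a purely one-dimensional set of complexity at most $t$. The parameters $t$ and $\tau$ are always at least $2$.

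\begin{proposition}\label{counting-prop}
Let $U\subseteq\A^N$ be a closed $\Q$-subvariety, let $\Psi:U(\C)\to\PP^m(\C)$ be quasi-polynomial, and let $Y\subseteq\PP^m$ be a closed complex subvariety. Suppose that for some $c$ and all $t$,
\begin{equation}\tag{$*$}
\parbox{0.84\textwidth}{every curve in $U$ of complexity at most $t$ contains a point $u$ with $\|u\|\leq\exp(t^c)$ and $\dist(\Psi(u),Y)\geq\exp(-t^c)$.}
\end{equation}
Then there is a constant $\kappa$ such that for all $t$, at most $t^\kappa$ points $u\in U(\Qb)$ of size at most $t$ satisfy $\dist(\Psi(u),Y)\leq\exp(-t^\kappa)$.
\end{proposition}

We use two standard facts on elimination in a fixed number of variables. Let $V\subseteq\A^N$ have complexity at most $t$.

\begin{itemize}
\item[(E1)] $V$ has $t^{O(1)}$ irreducible components over $\Q$. These components, and the Zariski closures of their coordinate projections, have degree and complexity $t^{O(1)}$. This follows from the geometric and arithmetic B\'ezout inequalities, by passing from Chow forms to equations \cite[\S\S1.2, 2.2]{KPS01}.
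\item[(E2)] Let a subset of $\R$ be defined by a fixed first-order formula over the ordered field $\R$, which may refer to $V(\C)\subseteq\R^{2N}$ and to integer parameters bounded by $e^t$. Then it has $t^{O(1)}$ boundary points, and each nonzero boundary point $a$ satisfies $\bigl|\log|a|\bigr|\leq t^{O(1)}$. This is effective quantifier elimination \cite[Theorem 14.16]{BPR06}.
\end{itemize}

The first lemma replaces an approximate complex equation by an exact integral one.

\begin{lemma}\label{box-lemma}
For each $k\geq1$ there is a constant $c$ with the following property. Let $P\in\C[x_1,\ldots,x_k]$ be nonzero of degree at most $d$, where $d\geq1$. Then there is a nonzero integer polynomial $Q$ of complexity at most $c\tau^2d$ which vanishes at every $\xi\in\Qb^k$ of size at most $\tau$ with
\[|P(\xi)|\leq\|P\|\exp(-c\tau^4d).\]
\end{lemma}

\begin{proof}
Assume $\|P\|=1$. Let $a=\lceil c_1\tau^2\rceil$, with $c_1$ to be chosen, and put $L=2k(a+3)d$ and $H=4^{(k+1)L}$. The space of polynomials of degree at most $L$ has dimension $p=\binom{L+k}{k}\leq H/4$. The products $PB$ with $\deg B\leq L-d$ form a subspace of codimension $q\leq pkd/L=p/(2a+6)$.

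Project the $(H+1)^p$ polynomials with coefficients in $\{0,\ldots,H\}$ to the orthogonal complement of this subspace. The images lie in a ball of radius $H\sqrt p$ in $\R^{2q}$. This ball is covered by at most
\[(4pH^{a+1})^{2q}\leq H^{2q(a+2)}<H^p\]
sets of diameter $H^{-a}$. So there is a nonzero integer polynomial $Q=PB+Q'$ of degree at most $L$ with $\|Q\|\leq H$ and $\|Q'\|\leq H^{-a}$. Gelfond's inequality \cite[Lemma 1.6.11]{BG06} gives $\|B\|\leq e^{kL}(H+1)$.

A point $\xi$ of size at most $\tau$ has $\|\xi\|\leq e^{\tau^2}$. Hence
\[|Q(\xi)|\leq e^{C\tau^2L}\bigl(|P(\xi)|+e^{-aL}\bigr).\]
On the other hand, Liouville's inequality gives $|Q(\xi)|\geq e^{-C\tau^2L}$ if $Q(\xi)\neq0$. Here $C$ depends only on $k$. Take $c_1=2C+1$. Then $Q(\xi)=0$ whenever $|P(\xi)|\leq e^{-aL}$, and $aL=O(\tau^4d)$.
\end{proof}

The second lemma says that a polynomial that is not small at one point of an irreducible curve is not small on any sheet of the curve. It is essential that the loss is linear in the degree $D$.

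\begin{lemma}\label{sheet-lemma}
Let $V\subseteq\A^N$ be purely one-dimensional of complexity at most $\tau$. Let $x$ be an affine linear function with integer coefficients bounded by $e^\tau$, such that $x:V\to\A^1$ is finite. Then there is a disc $\D\subseteq\{|\xi|\leq\exp(\tau^{O(1)})\}$, over which $x$ is a trivial covering, with the following property. Let $\Lambda$ be an irreducible component of $V$ over $\C$, let $v:\D\to\Lambda$ be a sheet, and let $u_0\in\Lambda$ with $\|u_0\|\leq e^\tau$. Then for every complex polynomial $G$ of degree at most $D$,
\[\frac1{\operatorname{area}\D}\int_\D\log|G\circ v|\ \geq\ \log|G(u_0)|-\tau^{O(1)}D .\]
\end{lemma}

\begin{proof}
Let $\cB\subseteq\C$ consist of $0$ and the images of the finitely many points of $V(\C)$ near which $x$ is not injective. Over $\C\setminus\cB$, the map $x$ is a covering of degree $\tau^{O(1)}$, and each $\Lambda$ is a connected component of this covering. By (E2) there is $T=\tau^{O(1)}$ such that $\cB$ has at most $T$ points, lies in $\{|\xi|\leq e^T/4\}$, and has mutual distances at least $4e^{-T}$. We may also assume $|x(u)|\leq e^T$ for $\|u\|\leq e^\tau$. For $\xi\notin\cB$, let $\D_\xi$ be the disc with centre $\xi$ and radius $\frac12\dist(\xi,\cB)$. Choose $\xi_*$ with $|\xi_*|=e^T$, not collinear with two points of $\cB$, and put $\D=\D_{\xi_*}$.

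Assume $G(u_0)\neq0$. We first show that on any sheet $v:\D_\xi\to\Lambda$, the function $f=\log|G\circ v|$ has mean oscillation $\tau^{O(1)}D$. Consider a horizontal chord of $\D_\xi$. For almost every $\phi$, the argument of $G\circ v$ has nonzero derivative at each point of the chord where it equals $\phi$ modulo $\pi$. Such a point gives an isolated solution $(u,u')=(v,\bar v)$ on $\Lambda\times\overline\Lambda$ of the equations
\[x(u)-x(u')=\text{const},\qquad e^{-i\phi}G(u)=e^{i\phi}\,\overline G(u').\]
By B\'ezout's theorem there are at most $(\deg\Lambda)^2D$ such solutions. Integrating over $\phi$, the total variation of the argument along the chord, away from the zeros of $G$, is at most $\pi(\deg\Lambda)^2D$. The same holds for vertical chords. By the Cauchy--Riemann equations, $\int_{\D_\xi}|\operatorname{grad}f|$ is at most $4\pi(\deg\Lambda)^2D$ times the radius of $\D_\xi$. The $L^1$ Poincar\'e inequality gives the claimed bound.

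Call $\int|d\xi|/\dist(\xi,\cB)$ the length of a path in $\C\setminus\cB$. A path of length $\ell$ is covered by a chain of $O(\ell+1)$ discs $\D_\xi$ in which consecutive discs share a fixed proportion of their areas. So under continuation of the sheet along the path, the mean of $f$ on $\D_\xi$ changes by at most $(\ell+1)\tau^{O(1)}D$.

By the maximum principle on $\Lambda\cap\{|x|\leq e^T\}$, there is $u_1\in\Lambda$ with $|x(u_1)|=e^T$ and $|G(u_1)|\geq|G(u_0)|$. By subharmonicity, the mean of $f$ on the sheet through $u_1$ over $\D_{x(u_1)}$ is at least $\log|G(u_0)|$. It therefore suffices to reach every sheet of $\Lambda$ over $\D$ from $u_1$ by a path of length $\tau^{O(1)}$.

First move along the circle $|\xi|=e^T$ to $\xi_*$. The group $\pi_1(\C\setminus\cB,\xi_*)$ is generated by loops that run straight towards a point of $\cB$, go around it at distance $e^{-T}$, and return. Push these loops radially out of the discs of radius $e^{-T}$ about the other points of $\cB$. Each then has length $O(T^2)$, as one sees from $\dist(\xi,\cB)^{-1}\leq\sum_{b\in\cB}|\xi-b|^{-1}$. They act transitively on the $\tau^{O(1)}$ sheets of $\Lambda$, so every sheet is reached by a word of length $\tau^{O(1)}$.
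\end{proof}

The third lemma is the inductive step. It does not assume $(*)$.

\begin{lemma}\label{step-lemma}
Let $U$, $\Psi$, $Y$ be as in the first sentence of Proposition \ref{counting-prop}. There is a constant $c$ with the following property. Let $V\subseteq U$ have pure dimension $k\geq1$ and complexity at most $\tau$. Let $\pi:\A^N\to\A^k$ be an affine linear map with integer coefficients bounded by $e^\tau$. Suppose that
\begin{enumerate}[label=(\roman*)]
\item $\|u\|\leq e^\tau(1+\|\pi(u)\|)$ on $V$;
\item each irreducible component $\Lambda_i$ of $V\cap\pi^{-1}(\A^1\times\{0\})$ over $\C$ contains a point $u_i$ with $\|u_i\|\leq e^\tau$ and $\dist(\Psi(u_i),Y)\geq e^{-\tau}$.
\end{enumerate}
Then there is a nonzero integer polynomial $Q$ on $\A^k$ of complexity at most $\tau^c$ such that $Q(\pi(u))=0$ for all $u\in V(\Qb)$ of size at most $\tau$ with $\dist(\Psi(u),Y)\leq\exp(-\tau^c)$.
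\end{lemma}

\begin{proof}
By (i), $\pi:V\to\A^k$ is finite, of some degree $\nu\leq\tau^{O(1)}$. The set in (ii) is purely one-dimensional. Let $R$ be a large power of $\tau$, to be chosen at the end.

Fix homogeneous equations $f_j$ for $Y$, all of the same degree. On unit vectors, $\max_j|f_j|$ is bounded above by a multiple of the distance to $Y$, and below by a multiple of a power of it. For each $i$, take the map $\theta_i$ that the definition of quasi-polynomial provides for $R$ and $u_i$. For a suitable $j$, the function $G_i=f_j\circ\theta_i$ satisfies $|G_i(u_i)|\geq e^{-C\tau}$.

Put $G=\sum a_iG_i$, with the $a_i$ chosen independently and uniformly in the unit disc. For each $i$, the probability that $|G(u_i)|\leq\epsilon|G_i(u_i)|$ is at most $\epsilon^2$. There are $\tau^{O(1)}$ indices. So we can choose $G$, holomorphic on the polydisc of radius $e^R$, such that
\[\sup|G|\leq\exp(R^a),\qquad |G(u_i)|\geq e^{-C\tau}\ \text{ for all }i,\]
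and $|G(u)|\leq\exp(R^a)\dist(\Psi(u),Y)$ at the points of $U$ in the polydisc. The constants $a$ and $C$ do not depend on $R$.

Let $D=\lceil40\nu R^a\rceil$, and let $\widetilde G$ be the Taylor polynomial of $G$ of degree $D$ at the origin. By Cauchy's estimates,
\[|G-\widetilde G|\leq e^{-RD/3}\qquad\text{for }\|u\|\leq e^{R/2}.\]
In particular $|\widetilde G(u_i)|\geq\frac12e^{-C\tau}$.

Let $P$ be the norm of $\widetilde G$ from $V$ to $\A^k$. For general $\xi$, the value $P(\xi)$ is the product of $\widetilde G$ over the fibre of $\xi$. By (i), $P$ is a polynomial of degree at most $\nu D$. By continuity, $P(\xi)$ is for every $\xi$ a product of $\nu$ values of $\widetilde G$ on the fibre. Every point of the fibre occurs in this product, because $V$ has pure dimension $k$ and so $\pi$ is open.

Apply Lemma \ref{sheet-lemma} to the set in (ii). On the resulting disc $\D\times\{0\}$, the polynomial $P$ is a product of $\nu$ functions of the form $\widetilde G\circ v$. So the mean of $\log|P|$ there is at least $-\tau^{O(1)}D$. Since $\D$ lies within distance $\exp(\tau^{O(1)})$ of the origin, we obtain
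\begin{equation}\label{norm-lower}
\|P\|\geq\exp(-\tau^{a'}D),
\end{equation}
where $a'$ does not depend on $R$.

Now let $u\in V(\Qb)$ have size at most $\tau$, and suppose $\dist(\Psi(u),Y)\leq e^{-RD}$. By (i), its whole fibre lies in the polydisc of radius $e^{R/2}$, if $R$ is a large enough power of $\tau$. We have $|\widetilde G(u)|\leq2e^{-RD/3}$, and $|\widetilde G|\leq2\exp(R^a)$ on the rest of the fibre. Hence $|P(\pi(u))|\leq e^{-RD/4}$. With \eqref{norm-lower}, this gives
\[|P(\pi(u))|\leq\|P\|\exp\Bigl(-\frac{R/4-\tau^{a'}}{\nu}\cdot\nu D\Bigr).\]
The size of $\pi(u)$ is $\tau^{O(1)}$, independently of $R$. So for a sufficiently large fixed power $R$ of $\tau$, Lemma \ref{box-lemma} applies with $d=\nu D$. Then $D$ is also $\tau^{O(1)}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{counting-prop}]
We prove the following by descending induction on $k$. There is a constant $\kappa_k$ such that the points of size at most $t$ with $\dist(\Psi(u),Y)\leq\exp(-t^{\kappa_k})$ lie in at most $t^{\kappa_k}$ algebraic subsets of $U$, each of dimension at most $k$ and complexity at most $t^{\kappa_k}$. This is clear for $k=\dim U$. For $k=0$ it gives the proposition, by (E1).

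Assume it for some $k\geq1$. By (E1) we may take the subsets to be irreducible over $\Q$. Let $V$ be one of them, of dimension $k$. The Chow form of its part at infinity has degree at most $\deg V$ in each variable. So there is a linear map $\pi:\A^N\to\A^k$, with integer entries between $0$ and $\deg V$, whose components have no common zero on that part. Then $\|u\|/(1+\|\pi(u)\|)$ is bounded on $V$, and by (E2) its supremum is at most $\exp(t^{O(1)})$. This is condition (i) of Lemma \ref{step-lemma}, and $(*)$ gives condition (ii), both with $\tau=t^{O(1)}$.

For $\kappa_{k-1}$ large enough, the points under consideration on $V$ therefore lie in $V\cap\{Q\circ\pi=0\}$. This set has complexity $t^{O(1)}$. It has dimension less than $k$ because $\pi$ is finite on $V$ and $Q\neq0$.
\end{proof}

\section{Proofs of the theorems}\label{proof-section}

We return to the varieties $U$ and the maps $y$ and $\Psi=\rh^{-1}\circ y$ of Proposition \ref{growth-prop}. Since the maps $y$ are quasi-finite and defined over $\Q$, every algebraic point of $\mb$ of size at most $t$ lifts to an algebraic point of size $O(t)$ on one of the $U$. By Proposition \ref{growth-prop}(a),
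\begin{equation}\label{two-sided}
\delta(\Psi(u))\leq(2+\log^+\|u\|)^c,\qquad \log^+\|y(u)\|\leq\delta(\Psi(u))^c .
\end{equation}
We verify $(*)$ by following a curve out to infinity.

\begin{lemma}\label{branch-lemma}
Let $\Lambda\subseteq\A^N$ be a curve of complexity at most $t$, on which the coordinate $u_i$ is not constant. For every sufficiently large fixed power $\tau$ of $t$, there is a holomorphic map $s\mapsto u(s)$ from $\{|s|\geq e^\tau\}$ to $\Lambda$ with the following properties. We have $u_i(s)=s^\nu$ for some integer $\nu\geq1$, and each coordinate $u_j(s)$ either vanishes identically or satisfies
\[|s|^{-\tau}\leq|u_j(s)|\leq|s|^\tau .\]
\end{lemma}

\begin{proof}
By (E1), the coordinates $u_i$ and $u_j$ satisfy on $\Lambda$ a nonzero integer polynomial relation of complexity $t^{O(1)}$. Regard it as a polynomial in $u_j$. When $|u_i|\geq\exp(t^{O(1)})$, those of its coefficients that are not identically zero have absolute values between $1$ and $|u_i|^{t^{O(1)}}$. So its nonzero roots have absolute values between $|u_i|^{-t^{O(1)}}$ and $|u_i|^{t^{O(1)}}$. In particular $u_i$ is proper over this region.

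Apply (E2) to the union of the conjugates of $\Lambda$. It shows that $u_i:\Lambda\to\C$ is also locally injective over such a region, and so is a covering there, of degree $t^{O(1)}$. Parametrize one connected component by $u_i=s^\nu$. By continuity, a coordinate that does not vanish identically satisfies the lower bound everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph-theorem}]
It suffices to prove (b). We may assume that the Betti point lifts to a given $U$, and that $z$ lies in a given standard chart $\A^m\subseteq\PP^m$. Consider the map
\[U\times\A^m\longrightarrow\PP^m\times\PP^m,\qquad(u,z)\longmapsto(\Psi(u),[1:z]),\]
followed by the Segre embedding. It is quasi-polynomial, as one sees from the coordinates $\theta(u)\otimes(1,z)$. Let $Y$ be the image of the diagonal. The distance to $Y$ is comparable to $\dist(\Psi(u),z)$. By Proposition \ref{counting-prop}, it remains to verify $(*)$ for a curve $\Lambda\subseteq U\times\A^m$ of complexity at most $t$.

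\medskip
\noindent\textbf{Case 1: $y(u)$ is constant on $\Lambda$.} Then $u$ is constant, so some coordinate of $z$ is not. Apply Lemma \ref{branch-lemma} to it, and take $s=e^\tau$ and $s=2e^\tau$. The two points of $\Lambda$ have norm at most $\exp(\tau^{O(1)})$, and their $z$-components differ by at least $1$ in one coordinate. So these components are at chordal distance at least $\exp(-\tau^{O(1)})$. One of them is at least half that far from $\Psi(u)$.

\medskip
\noindent\textbf{Case 2: some coordinate of $y(u)$ is not constant.} Apply Lemma \ref{branch-lemma} to this coordinate, obtaining $(u(s),z(s))$. The entries of $(1,z(s))$ are meromorphic at $s=\infty$. Divide them by one with the largest pole order. The ratios are holomorphic on $\{|s|\geq e^\tau\}\cup\{\infty\}$ and are bounded by $e^{2\tau^2}$ on the boundary circle. By the Schwarz lemma, there is $z_\infty\in\PP^m$ with
\[\dist(z(s),z_\infty)\leq Ce^{3\tau^2}/|s| .\]

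Let $s_1=e^{4\tau^2}$ and $s_2=e^b$, where $b\geq4\tau^2$, and put $x_i=\Psi(u(s_i))$. Suppose that $\dist(x_i,z(s_i))\leq e^{-\tau^2}$ for both $i$. Then $\dist(x_1,x_2)\leq Ce^{-\tau^2}$. By \eqref{two-sided}, $\delta(x_1)\leq\tau^{O(1)}$. For $\tau$ large, $x_2$ is thus much closer to $x_1$ than $x_1$ is to $\partial\mdr$, and so $\delta(x_2)\leq2\delta(x_1)$. By \eqref{two-sided} again,
\[b\leq\log\|y(u(s_2))\|\leq\delta(x_2)^c\leq\tau^{O(1)},\]
with an exponent independent of $b$. This is false when $b$ is a large enough power of $\tau$. Hence one of the two points satisfies $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{affine-theorem}]
Let $Y$ be the closure of $Z$ in $\PP^m$. Since $Z$ is closed in $\mdr$, we have $Y\setminus Z\subseteq\partial\mdr$. By Proposition \ref{counting-prop}, it suffices to verify $(*)$ for each $U$.

Fix a closed embedding $\varphi:Z\to\A^l$. We first extend it to a nearly holomorphic map near $Z$. There are finitely many homogeneous polynomials $Q_\alpha$ without common zero on $Z$, and vectors of homogeneous polynomials $P_\alpha$, all of the same degree, such that $P_\alpha=\varphi Q_\alpha$ on $Z$. On the open subset of $\PP^m$ where some $Q_\alpha$ is nonzero, put
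\[\widetilde\varphi=\frac{\sum\overline{Q}_\alpha P_\alpha}{\sum|Q_\alpha|^2},\qquad\text{so that}\qquad\bar\partial\widetilde\varphi=\frac{\sum(P_\alpha-\widetilde\varphi\,Q_\alpha)\,d\overline Q_\alpha}{\sum|Q_\alpha|^2}.\]
At the points of $Z$ we have $\widetilde\varphi=\varphi$ and $\bar\partial\widetilde\varphi=0$.

The functions $\delta$ and $2+\|\varphi\|$ are both proper on $Z$. By (\L), each is bounded by a power of the other, and $\sum|Q_\alpha|^2\geq\delta^{-c}$ on unit vectors representing points of $Z$. Consequently, for a large constant $c_1$, the following holds. If $x\in\mdr$ and $\dist(x,Y)\leq\delta(x)^{-c_1}$, then a nearest point of $Y$ lies in $Z$, and the first two derivatives of $\widetilde\varphi$ are at most $\delta(x)^{O(1)}$ between that point and $x$. For such $x$ we get
\begin{equation}\label{extension}
\|\widetilde\varphi(x)\|\leq\delta(x)^c,\quad\ \delta(x)\leq(2+\|\widetilde\varphi(x)\|)^c,\quad\ \|\bar\partial\widetilde\varphi(x)\|\leq\delta(x)^c\dist(x,Y).
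\end{equation}

Let $\Lambda\subseteq U$ be a curve of complexity at most $t$. Since $y$ is quasi-finite, some coordinate of $y$ is not constant on $\Lambda$. Apply Lemma \ref{branch-lemma} to it, and put $x(s)=\Psi(u(s))$. Let $b$ be a large power of $\tau$, and consider the annulus $e^{\tau+1}\leq|s|\leq e^b$. On it $\|u(s)\|\leq e^{\tau b}$, and $\delta(x(s))\leq b^{O(1)}$ by \eqref{two-sided}. The derivative of $x(s)$ is at most $\exp(b^{O(1)})$ there. This follows from Cauchy's estimates, applied to $u(s)$ and to the map $\theta$ attached to the point $u(s)$.

Suppose that $\dist(x(s),Y)\leq\exp(-b^{c_2})$ on the whole annulus, where $c_2$ is a large constant. By \eqref{extension}, the function $F(s)=\widetilde\varphi(x(s))$ satisfies
\[\|F\|\leq b^{O(1)},\qquad\|\partial F/\partial\bar s\|\leq e^{-2b}.\]
On the inner circle we have the better bound $\|F\|\leq\tau^{O(1)}$, with an exponent independent of $b$. By Stokes' theorem, the means of $F$ on the two boundary circles differ by $O(e^{-b})$.

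Apply the Cauchy--Pompeiu formula at $s_0=e^{b/2}$. The integral over the outer circle differs from the mean of $F$ on that circle by at most $b^{O(1)}e^{-b/2}$. The integral over the inner circle is at most $b^{O(1)}e^{\tau-b/2}$. The area term is $O(e^{-b})$. Hence $\|F(s_0)\|\leq\tau^{O(1)}$. By \eqref{two-sided} and \eqref{extension},
\[b/2\leq\log\|y(u(s_0))\|\leq\delta(x(s_0))^c\leq\tau^{O(1)},\]
again with an exponent independent of $b$. This is false when $b$ is a large enough power of $\tau$. So some point of the annulus satisfies $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion-theorem}]
The analytic set $\rh(Z)$ is irreducible, so $W$ is irreducible. Put $k=\dim W$.

Suppose that (a) holds. If $k=0$, then (b) clearly fails. If $k\geq1$, choose a finite linear projection $W\to\A^k$ with rational coefficients. For some $\epsilon>0$ and all large $t$, the integer points of $[0,e^{\epsilon t}]^k$ lift to points of $W$ of size at most $t$. An algebraic set of dimension less than $k$ containing these lifts projects into a hypersurface containing the whole grid. So its degree is at least $e^{\epsilon t}$, and (b) fails.

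Suppose that (a) fails, so that $\dim Z<k$. In each $U$, consider the preimage under $y$ of the union of the Galois conjugates of $W$. Let $V$ run through the finitely many $\Q$-irreducible components of these preimages. They have dimension at most $k$. Those of smaller dimension contribute a fixed algebraic set of dimension less than $k$.

For $V$ of dimension $k$, fix an integral linear map $\pi:\A^N\to\A^k$ such that $\|u\|/(1+\|\pi(u)\|)$ is bounded on $V$. Let $Y$ be the closure of $Z$ in $\PP^m$. The closed analytic set $V\cap\Psi^{-1}(Y)$ has dimension at most $\dim Z$. So its image under the finite map $\pi$ is a proper analytic subset of $\C^k$, and misses a rational point. After translating and rescaling $\pi$, we may assume that this point is the origin.

Every component of $V\cap\pi^{-1}(\A^1\times\{0\})$ meets the fibre over the origin. Hence Lemma \ref{step-lemma} applies to $V$ and $\pi$ for all large $\tau$. Taking $\tau=O(t)$, we find that the lifts to $V$ of the points in (b) lie in $V\cap\{Q\circ\pi=0\}$, with $Q\neq0$ of degree $t^{O(1)}$. The closure of the image of this set in $\mb$ has dimension less than $k$ and degree $t^{O(1)}$. This proves (b).
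\end{proof}

\end{document}
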